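\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\p}{\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{The exact exponential growth of the resolvent for\\ non-self-adjoint operators with double characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
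We determine the exact exponential growth rate of the resolvent inside the pseudospectrum for two classes of non-self-adjoint operators on $\R^n$, in any dimension. The first consists of the quadratic operators $q^w(x,D)$ with $\Re q\ge 0$ and trivial singular space. Outside the cone spanned by the eigenvalues, we find $\norm{(q^w(x,D)-\lambda)^{-1}}$ up to a factor $|\lambda|^{1/2}$, and up to a constant on almost every ray. The exponent is a support function of the set of complex times at which $e^{-tq^w(x,D)}$ is unbounded. Inside the cone, we obtain the rate under a non-resonance condition that is automatic for $n=2$. The second class consists of analytic semiclassical operators having such a quadratic approximation, and includes Kramers--Fokker--Planck operators. For $\lambda$ in the pseudospectral sectors outside the cone, in a neighborhood of $0$ independent of $h$, we prove that the resolvent norm is $e^{\A(\lambda)/h}$ up to polynomial factors. Here $\A(\lambda)$ is the largest action in a family of complex trajectories of energy $\lambda$ with real endpoints.
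\end{abstract}

\section{Introduction and Statement of Results}

This paper concerns the size of the resolvent of non-self-adjoint operators with double characteristics. The basic example is the Weyl quantization $q^w=q^w(x,D)$ of a complex quadratic form $q$ on $\R^{2n}$ with $\Re q\ge0$, acting on its maximal domain in $L^2(\R^n)$. Let $H_q=(q'_\xi,-q'_x)$ be the Hamilton field of $q$, and let $F=\frac12H_q$ be the Hamilton matrix. We assume throughout that the \emph{singular space}
\[
S=\bigcap_{j=0}^{2n-1}\ker\big[(\Re F)(\Im F)^j\big]\cap\R^{2n}
\]
is $\{0\}$. This holds when $\Re q$ is positive definite, and also for many non-elliptic forms. By Hitrik and Pravda-Starov \cite{HP09}, the spectrum is then
\[
\Spec(q^w)=\{\rho+\alpha\cdot\mu:\alpha\in\N^n\},\qquad \rho=\tfrac12(\mu_1+\dots+\mu_n),
\]
where $\mu_1,\dots,\mu_n$ are the eigenvalues of $-2iF$ with positive real part. Two closed convex sectors of the right half-plane are attached to $q$:
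\[
\mathcal C=\Big\{\sum a_j\mu_j:a_j\ge0\Big\}\ \subset\ \Sigma=\overline{q(\R^{2n})}.
\]
The first contains the spectrum and the second the numerical range. We write $\Sigma^\circ\setminus\mathcal C=\Gamma_+\cup\Gamma_-$, where $\Gamma_+$ lies above $\mathcal C$ and $\Gamma_-$ below it.

The long-time decay of the semigroup $e^{-tq^w}$ is determined by the spectrum. White \cite{W} proved that its $L^r\to L^s$ norm decays at the exact rate $\Re\rho$ for all $1\le r\le s\le\infty$. The stability of the spectrum is instead governed by the norm of the resolvent, which the eigenvalues do not control. Davies \cite{Da} discovered that this norm grows rapidly along rays in $\Sigma^\circ$ for the rotated harmonic oscillator; see also \cite{Bo}. For non-normal elliptic $q$, a lower bound $e^{|\lambda|/C}$ follows from \cite{DSZ} and \cite{PS}. Upper bounds $e^{C|\lambda|}$ away from $\mathcal C$ were proved by Hitrik, Sj\"ostrand and Viola \cite{HSV} in the elliptic case, and by Viola \cite{V2} when $S=\{0\}$. These works also bound the resolvent inside $\mathcal C$, but they do not identify the constant in the exponent.

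For analytic semiclassical operators the gap is wider. As stressed in \cite{HSV}, the general lower and upper bounds are $e^{1/(Ch)}$ and $e^{C/h^n}$. Near a doubly characteristic point, polynomial bounds are known when $|\lambda|$ is $\OO(h)$ or slightly larger \cite{HSS,HP10,V1,Ma}. Exact exponents have been found in dimension one, for spectral projections \cite{DK} and for resolvents \cite{BM}. In higher dimensions we know of such results for generic spectral projections of quadratic operators \cite{V2} and for a weighted $\bar\p$-operator on the torus \cite{SV}. To our knowledge, even the existence of an exponential rate for the resolvent has been open for quadratic operators with $n\ge2$.

Our goal is to compute this rate, and we give two descriptions of it. The first uses the set
\[
\Omega=\{t\in\C: e^{-tq^w}\text{ is bounded on }L^2(\R^n)\},
\]
where $e^{-tq^w}$ is first defined on the span of the generalized eigenfunctions. Aleman and Viola \cite{AV} showed that $\Omega$ is given by a matrix inequality, recalled in (\ref{Omega}) below.

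The second description is classical. For a holomorphic symbol $p$, let $\kappa_t=\exp(-itH_p)$, $t\in\C$. A \emph{returning trajectory of energy $\lambda$} is a pair $(X,t)\in\R^{2n}\times\C$ such that
\[
p(X)=\lambda,\qquad \kappa_t(X)\in\R^{2n}.
\]
Its \emph{action} is $-\Im\int\xi\cdot dx$, the integral being taken along $\kappa_{st}(X)$, $0\le s\le1$.

\begin{theorem}\label{T1}
Assume that $\Re q\ge0$ and $S=\{0\}$. For $\lambda\in\Gamma_\pm$, put
\begin{equation}\label{Aq}
\A_q(\lambda)=\sup\{\Re(\lambda t): t\notin\Omega,\ \pm\Im t\ge0\}.
\end{equation}
\begin{enumerate}
\item We have $0<\A_q(\lambda)<\infty$, and $\A_q(\lambda)$ is the largest action of a returning trajectory of $q$ with energy $\lambda$ and $\pm\Im t\ge0$.
\item For each compact set $\K\subset\Gamma_+\cup\Gamma_-$ of unit vectors, there are $C,c>0$ such that
\begin{equation}\label{main1}
c\,|\lambda|^{-1/2}e^{\A_q(\lambda)}\le\norm{(q^w-\lambda)^{-1}}\le C\,e^{\A_q(\lambda)},\qquad \lambda/|\lambda|\in\K,\quad|\lambda|\ge C.
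\end{equation}
\item On almost every ray in $\Gamma_+\cup\Gamma_-$, we have $\norm{(q^w-\lambda)^{-1}}\asymp|\lambda|^{-1/2}e^{\A_q(\lambda)}$ as $\lambda\to\infty$.
\end{enumerate}
\end{theorem}

The description by trajectories remains valid without any exact solvability. Let $P=(p+hp_1)^w(x,hD)$ on its maximal domain, where $p$ and $p_1$ are independent of $h$ and holomorphic in a tube $|\Im X|<1/C$. We make three assumptions.
\begin{enumerate}
\item[(A1)] On $\R^{2n}$, the function $\Re p$ is non-negative and has bounded second derivatives. In the tube, $|p'(X)|\le C(1+|X|)$ and $|p''(X)|+|p_1(X)|\le Cm(\Re X)$, where $m=(1+\Re p)^{1/2}$.
\item[(A2)] We have $p=q+\OO(|X|^3)$ at $0$, where $q$ is a quadratic form with $S=\{0\}$. No complete real trajectory of $H_{\Im p}$ other than $\{0\}$ is contained in $\{\Re p=0\}$.
\item[(A3)] For each $\epsilon>0$ there are a constant $C$ and a smooth real function $f$ with bounded first and second derivatives such that, outside a compact subset of $\R^{2n}$, we have $|f|\le\epsilon$ and $C\Re p+H_{\Im p}f\ge1$.
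\end{enumerate}
The sectors $\Gamma_\pm$ below are those of the quadratic approximation $q$.

\begin{theorem}\label{T2}
Assume (A1)--(A3). Let $\K\subset\Gamma_\pm$ be a compact set of unit vectors, and let $L$ be sufficiently large. For small $\lambda$ with $\lambda/|\lambda|\in\K$, let $\A_p(\lambda)$ be the largest action of a returning trajectory $(X,t)$ of $p$ with energy $\lambda$ and
\begin{equation}\label{adm}
|X|\le L|\lambda|^{1/2},\qquad |t|\le L,\qquad\pm\Im t\ge0 .
\end{equation}
This maximum exists, it is independent of $L$ once $|\lambda|$ is small enough, and $\A_p(\lambda)=\A_q(\lambda)+\OO(|\lambda|^{3/2})$. There are $C,c>0$ such that, if $\lambda/|\lambda|\in\K$ and $Ch\le|\lambda|\le c$, then $\lambda\notin\Spec(P)$ and
\begin{equation}\label{main2}
\frac{c}{(h|\lambda|)^{1/2}}\,e^{\A_p(\lambda)/h}\le\norm{(P-\lambda)^{-1}}\le\frac Ch\Big(\frac{|\lambda|}h\Big)^n e^{\A_p(\lambda)/h}.
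\end{equation}
In particular, $h\log\norm{(P-\lambda)^{-1}}\to\A_p(\lambda)$ as $h\to0$ for each such fixed $\lambda$.
\end{theorem}

Our last result concerns the interior of $\mathcal C$, where $\lambda$ moves among the eigenvalues.

\begin{theorem}\label{T3}
Assume that $\Re q\ge0$, that $S=\{0\}$, and that $\mu_1,\dots,\mu_n$ are linearly independent over $\mathbb Q$. Let $\lambda\to\infty$ in such a way that $\lambda/|\lambda|\to\omega\in\mathcal C^\circ$ and $\dist(\lambda,\Spec(q^w))\ge e^{-o(|\lambda|)}$. Then
\[
|\lambda|^{-1}\log\norm{(q^w-\lambda)^{-1}}\longrightarrow\A_q(\omega),
\]
where $\A_q(\omega)\in[0,\infty)$ is given by the finite-dimensional minimax formula (\ref{Ainner}).
\end{theorem}

We add some comments on the scope of these results. When $n=2$, the independence condition holds as soon as $\mathcal C^\circ\ne\emptyset$. Theorems \ref{T1} and \ref{T3} thus give the rate in all but at most two directions of $\Sigma^\circ$, for every $q$ if $n\le2$ and for almost every $q$ in general. We do not treat the edges of $\mathcal C$, nor its interior for resonant or non-quadratic symbols. Some hypothesis is needed in $\mathcal C$, since Jordan blocks can cause superexponential growth there \cite{HSV}. Theorems \ref{T1} and \ref{T2} allow both resonances and Jordan blocks.

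The rate (\ref{Aq}) is easy to evaluate. For Davies' operator $e^{-i\theta}D^2+e^{i\theta}x^2$, $0<\theta<\pi/2$, the normal form in \cite[Section 1.2]{AV} gives $\Omega=\{\sinh(2\Re t)\ge\tan\theta\,|\sin(2\Im t)|\}$. Hence
\[
\A_q(e^{i\beta})=\tfrac12\max_{s\ge0}\big(\cos\beta\,\operatorname{arsinh}(\tan\theta\sin s)-s|\sin\beta|\big),\qquad0<|\beta|<\theta .
\]
As $\beta\to0$ this tends to $\frac14\log\frac{1+\sin\theta}{1-\sin\theta}$, in agreement with the growth of the spectral projections found in \cite{DK}. For the Kramers--Fokker--Planck form $q=\eta^2+v^2/4+i(v\xi-ax\eta)$ with $a>0$, we find, with $\nu^2=\frac14-a$,
\[
\Omega=\Big\{\Re t\ge0:\ |\cosh\nu t|^2+\big(a+\tfrac14\big)\big|\nu^{-1}\sinh\nu t\big|^2\le\cosh\Re t\Big\}.
\]

Assumption (A3) holds with $f=0$ if $\Re p\ge c>0$ near infinity. Every quadratic form with $S=\{0\}$ satisfies (A1)--(A3): take $f=2\int_0^\epsilon(1-s/\epsilon)\,b\circ\exp(sH_{\Im q})\,ds$ with $b=\Re q/(1+\Re q)$, so that $2b+H_{\Im q}f\to2$ at infinity. Theorem \ref{T2} also applies to
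\[
v\cdot h\p_x-V'(x)\cdot h\p_v-h^2\Delta_v+\tfrac14|v|^2\qquad\text{and}\qquad-h^2\Delta+iV(x).
\]
Here $V$ is real, holomorphic with bounded Hessian in a tube, and satisfies $V(0)=0$, $V'(0)=0$ and $|V'(x)|\ge c\min(|x|,1)$. To check (A3), let $Y=(v,\eta)$ in the first case and $Y=\xi$ in the second. Put $Y'=H_{\Im p}Y$, and take $f=\chi(Y)\,Y\cdot Y'/|Y'|^2$ near infinity, where $\chi=1$ near $0$ and $\chi$ has small support.

We now indicate the main ideas. We use the normal form and the evolving weights of \cite{HSV,V2,AV,W}, and, as in \cite{Sj10}, we view the resolvent as the Laplace transform of the semigroup. Moving the contour of integration inside $\Omega$ gives an upper bound. The key observation is that the best contour loses nothing. At a point where it touches $\p\Omega$, a suitable pair of coherent states produces a saddle point that is automatically non-degenerate and the only dominant one. The resulting duality (\ref{Aq}) resembles P\'olya's theorem on indicator diagrams. Such saddle points persist under analytic perturbations, which leads to Theorem \ref{T2}. Inside $\mathcal C$ the nearby eigenvalues also contribute, and we exclude cancellation among them by the maximum principle for a plurisubharmonic limit.

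Section 2 fixes the normal form. Section 3 studies complex times and proves Theorem \ref{T1}. Section 4 establishes two properties of the semigroup generated by $P$, from which Theorem \ref{T2} is deduced in Section 5. Theorem \ref{T3} is proved in Section 6.

\section{The Normal Form on the FBI Transform Side}

We work with $Q=q^w(x,hD)$, which is unitarily equivalent to $hq^w$. The following facts are contained, after a dilation, in Propositions 2.1 and 3.1 of \cite{W} and Theorem 1.1 of \cite{AV}. There are a strictly convex real quadratic form $\Phi$ on $\C^n$ and a unitary metaplectic FBI transform from $L^2(\R^n)$ onto
\[
H_\Phi=\operatorname{Hol}(\C^n)\cap L^2(\C^n,e^{-2\Phi/h}L(dz))
\]
with the following properties. Its complex linear canonical transformation maps $\R^{2n}$ onto $\Lambda_\Phi=\{(z,\frac2i\Phi'_z(z))\}$, and carries $q$ to $\tilde q(z,\zeta)=iBz\cdot\zeta$, where $B$ has the eigenvalues $\mu_1,\dots,\mu_n$. On $H_\Phi$,
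\[
Q=hBz\cdot\p_z+h\rho,\qquad G(t)u(z):=e^{-tQ/h}u(z)=e^{-\rho t}u(e^{-tB}z).
\]
The form $R_t(z)=\Phi(z)-\Phi(e^{-tB}z)$ is positive definite for $t>0$, and
\begin{equation}\label{Omega}
\Omega=\{t\in\C:R_t\ge0\}.
\end{equation}
From now on all operators act on $H_\Phi$, and $\tilde p$ denotes the transform of a symbol $p$.

We equip $\C^n$ with the real Euclidean norm $|z|=(2\Phi(z))^{1/2}$ and set $w^\flat=2\Phi'_z(w)$. The corresponding scalar product is $\Re(z\cdot w^\flat)$. The real phase space is parametrized by $w\mapsto(w,-iw^\flat)\in\Lambda_\Phi$, and the value of $q$ at this point is $Bw\cdot w^\flat$.

We use two families of unit vectors in $H_\Phi$: the exponentials $e_w$ and the normalized reproducing kernels $k_z$. They satisfy
\begin{equation}\label{coh}
e_w(z)=c_\Phi h^{-n/2}e^{(z\cdot w^\flat-\Phi(w))/h},\qquad |(u,k_z)|=c'_\Phi h^{n/2}|u(z)|e^{-\Phi(z)/h}.
\end{equation}
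On $\R^n$, each family consists, up to phase factors, of the phase space translates of a single Gaussian. Thus $|(u,e_w)|$ also has the second form in (\ref{coh}), for another metaplectic FBI transform. For a suitable constant $C_0$, the maps $u\mapsto C_0h^{-n/2}(u,e_\bullet)$ and $u\mapsto C_0h^{-n/2}(u,k_\bullet)$ are isometries into $L^2(\C^n)$.

Let $p=q+\OO(|X|^3)$ be holomorphic near $0$, and let $T>0$ be arbitrary. The differential of $\kappa_t$ at $0$ is $(z,\zeta)\mapsto(e^{tB}z,e^{-tB^T}\zeta)$, which is block diagonal. Hence, for $|t|\le T$ and $(z,\eta)$ near $0$, the method of characteristics gives a holomorphic solution of
\begin{equation}\label{eik}
\p_t\phi+\tilde p(z,-i\phi'_z)=0,\qquad\phi(0,z,\eta)=z\cdot\eta .
\end{equation}
It satisfies
\begin{equation}\label{gen}
\kappa_t(\phi'_\eta,-i\eta)=(z,-i\phi'_z),\qquad\phi(t,z,\eta)=e^{-tB}z\cdot\eta+\OO(|z|^3+|\eta|^3).
\end{equation}
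When $p=q$ there is no remainder, and $\phi$ is defined globally. We put
\[
\Psi_\lambda(t,z,w)=\lambda t+\phi(t,z,w^\flat)-\Phi(z)-\Phi(w).
\]

\begin{proposition}\label{crit}
The critical points $(t,z,w)$ of $\Re\Psi_\lambda$ are exactly the returning trajectories of energy $\lambda$ near $0$, running from $w$ to $z$ in time $t$. The critical value is the action.
\end{proposition}

\begin{proof}
The critical point equations are $\tilde p(z,-i\phi'_z)=\lambda$, $\phi'_z=z^\flat$ and $\phi'_\eta=w$. With (\ref{gen}) and conservation of energy, this proves the first claim. Integration of (\ref{eik}) along the trajectory gives $\phi=w\cdot w^\flat+i\int\zeta\cdot dz-\lambda t$, so that
\[
\Re\Psi_\lambda=\Phi(w)-\Phi(z)-\Im\int\zeta\cdot dz .
\]
On $\Lambda_\Phi$ we have $-\Im(\zeta\cdot dz)=d\Phi$. The right-hand side is therefore $-\Im\oint\zeta\cdot dz$, where the trajectory is closed by a path in $\Lambda_\Phi$. This integral is a symplectic invariant, and in the original coordinates the real closing path contributes nothing.
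\end{proof}

\section{The Evolution Semigroup at Complex Times}

In this section $p=q$. We fix a compact set $\K\subset\Gamma_+$ of unit vectors. Here and in Section 5, the case of $\Gamma_-$ is identical, with the lower half-plane in place of the upper one. For $\omega\in\K$ we write $\psi_\omega$ for the phase $\Psi_\omega$ associated to $q$. Completing the square gives
\begin{equation}\label{square}
\Re\psi_\omega(t,z,w)=\Re(\omega t)-R_t(z)-\Phi(e^{-tB}z-w).
\end{equation}
We also note that the differential of $R_t(z)$ with respect to $t$ is
\begin{equation}\label{dR}
\delta t\mapsto\Re\big((Bw\cdot w^\flat)\,\delta t\big),\qquad w=e^{-tB}z .
\end{equation}

We parametrize the closed upper half-plane by
\[
t=r+i\bar\omega s,\qquad r\in\R,\quad s\ge0,
\]
so that $\Re(\omega t)=r\Re\omega$. Since $\omega$ lies above $\mathcal C$, all eigenvalues of $i\bar\omega B$ have positive real part. The same is true of $B$, and hence
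\begin{equation}\label{decay}
|e^{-tB}|\le Ce^{-c(r+s)},\qquad r,s\ge0 .
\end{equation}
Thus the part of $\C\setminus\Omega$ where $r,s\ge0$ is bounded, and $\A_q(\omega)<\infty$.

Since $\omega\in\Sigma^\circ$, there is $w$ with $\arg(Bw\cdot w^\flat)>\arg\omega$. Take $t$ small with $\frac\pi2-\arg(Bw\cdot w^\flat)<\arg t<\frac\pi2-\arg\omega$. Then $\Im t>0$, $\Re(\omega t)>0$, and $R_t(w)<0$ by (\ref{dR}). Hence $\A_q(\omega)>0$. As a supremum of linear functions, $\A_q$ is convex, and so continuous, on $\Gamma_+$.

Put $r_\omega=\A_q(\omega)/\Re\omega$. Let $\gamma_\omega$ be the segment $[0,r_\omega]$ followed by the half-line $r=r_\omega$, $s\ge0$. The closed set $\Omega$ contains $[0,\infty)$ and the region $r\ge r_\omega$, $s\ge0$. Therefore $\gamma_\omega\subset\Omega$, and (\ref{square}) gives
\begin{equation}\label{oncontour}
\Re\psi_\omega(t,z,w)\le\A_q(\omega),\qquad t\in\gamma_\omega,\quad z,w\in\C^n .
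\end{equation}
Let $\M$ be the set of all $(\omega,t,z,w)$ such that $\omega\in\K$, $\Im t\ge0$, and $(t,z,w)$ is a critical point of $\Re\psi_\omega$ with critical value $\A_q(\omega)$.

\begin{proposition}\label{geom}
\begin{enumerate}
\item For each $\omega\in\K$, the number $\A_q(\omega)$ is the largest critical value of $\Re\psi_\omega$ in $\Im t\ge0$.
\item The set $\M$ is compact, and on it $r=r_\omega$ and $s>0$.
\item There is $c>0$ such that, for all $(\omega,t_*,z,w)\in\M$,
\begin{equation}\label{saddle}
\Re\psi_\omega(t,z,w)\le\A_q(\omega)-c\min(|t-t_*|^2,1),\qquad t\in\gamma_\omega .
\end{equation}
\item If equality holds in (\ref{oncontour}) and $\p_t\psi_\omega(t,z,w)=0$, then $(\omega,t,z,w)\in\M$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{hopf}
\begin{gathered}
t=r_\omega+i\bar\omega s,\quad s\ge0,\quad z\ne0,\quad R_t(z)=0,\quad w=e^{-tB}z\\
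\Longrightarrow\quad s>0\ \text{ and }\ Bw\cdot w^\flat\in(0,\infty)\,\omega .
\end{gathered}
\end{equation}
We have $s>0$ because $R_{r_\omega}$ is positive definite. The function $t'\mapsto R_{t'}(z)$ is thus non-negative on a half-disc centered at $t$, and vanishes at $t$. Its Laplacian is negative, since $\Phi$ is strictly plurisubharmonic and $Bw\neq0$. If its differential vanished at $t$, its Hessian would be non-negative on a half-plane and hence everywhere, which is impossible. The differential is therefore a positive multiple of that of $\Re(\omega t')$, and (\ref{dR}) gives (\ref{hopf}).

At a critical point of $\Re\psi_\omega$ we have $w=e^{-tB}z$, $R_t(z)=0$ and $Bw\cdot w^\flat=\omega$, and the critical value is $\Re(\omega t)$. If $r>r_\omega$ and $s\ge0$, then again $s>0$, so $t$ is interior to $\Omega$. Then $t'\mapsto R_{t'}(z)$ has a local minimum at $t$, which contradicts (\ref{dR}). So no critical value exceeds $\A_q(\omega)$.

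Conversely, a maximizing sequence in (\ref{Aq}) accumulates at a point $t\in\p\Omega$ with $r=r_\omega$. The form $R_t\ge0$ vanishes at some $z\ne0$. By (\ref{hopf}) we may rescale $z$ so that $Bw\cdot w^\flat=\omega$, and then $(\omega,t,z,w)\in\M$. This proves Point 1.

The set $\M$ is closed, and $t$ is bounded on it by (\ref{decay}). Suppose that $|z|\to\infty$ along a sequence in $\M$. A limit point of $(\omega,t,z/|z|)$ would satisfy the hypotheses of (\ref{hopf}) with $Bw\cdot w^\flat=0$. This is impossible, and Point 2 follows.

For Point 3, on the half-line we have
\[
\Phi(e^{-tB}z-w)=\Phi\big((e^{-(s-s_*)i\bar\omega B}-1)w\big).
\]
The matrix $i\bar\omega B$ has no purely imaginary eigenvalue. So this expression is positive for $s\ne s_*$, vanishes to exactly second order at $s_*$, and tends to $\Phi(w)>0$ as $s\to\infty$. On $[0,r_\omega)$ we have $\Re(\omega t)<\A_q(\omega)$. Now (\ref{saddle}) follows from (\ref{square}) and compactness.

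Finally, a point of equality in (\ref{oncontour}) is a maximum with respect to $(z,w)$. This gives Point 4.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Point 1 follows from Propositions \ref{crit} and \ref{geom}. Put $h=1/|\lambda|$, $\omega=h\lambda$ and $\Res=(Q-\omega)^{-1}$, so that $\norm{(q^w-\lambda)^{-1}}=h\norm{\Res}$.

For $t\in\Omega$, a change of variables gives $\norm{u\circ e^{-tB}}\le|\det e^{tB}|\,\norm u$. When $|e^{-tB}|\le\frac12$, the pointwise bound contained in (\ref{coh}) gives $\norm{u\circ e^{-tB}}\le C\norm u$. With (\ref{decay}) and $\Re(\rho t)\ge cs$, we obtain
\begin{equation}\label{Gbound}
\norm{G(t)}\le Ce^{-cs},\qquad t\in\Omega,\quad r,s\ge0 .
\end{equation}
Applying $Q-\omega$ under the integral sign, we see that
\begin{equation}\label{laplace}
\Res=\frac1h\int_{\gamma_\omega}e^{\omega t/h}G(t)\,dt .
\end{equation}
This gives the upper bound in (\ref{main1}).

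Next take $(\omega,t_*,z,w)\in\M$. By (\ref{coh}) and (\ref{laplace}),
\[
\norm\Res\ge|(\Res e_w,k_z)|=\frac{c_\Phi c'_\Phi}{h}\Big|\int_{\gamma_\omega}e^{\psi_\omega(t,z,w)/h}e^{-\rho t}\,dt\Big| .
\]
By (\ref{saddle}), the critical point $t_*$ is non-degenerate and is the only maximum of $\Re\psi_\omega$ on the contour. The method of steepest descent shows that the modulus of the integral is $\asymp h^{1/2}e^{\A_q(\omega)/h}$, uniformly on $\M$. This gives the lower bound.

For Point 3, recall that the convex homogeneous function $\A_q$ has a second order Taylor expansion at almost every unit vector $\omega$. We have $\Re(\omega't_*)\le\A_q(\omega')$, with equality at $\omega'=\omega$. So for such $\omega$,
\[
\Re(\omega't)\le\A_q(\omega')\le\Re(\omega't_*)+C|\omega'-\omega|^2,\qquad t\notin\Omega,\quad\Im t\ge0,
\]
when $\omega'$ is near $\omega$. For $\omega'=(1-i\epsilon)\omega$ this reads $(r-r_\omega)\Re\omega'+\epsilon(s-s_*)\le C\epsilon^2$. Choose $\epsilon$ to be a small multiple of $\operatorname{sgn}(s-s_*)\min(|s-s_*|,1)$. We find that $\Omega$ contains the curve
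\[
r=r_\omega-c\min(|s-s_*|^2,1),\qquad s\ge0,
\]
for some small $c>0$. Formula (\ref{laplace}) holds also with this curve in place of the half-line, and (\ref{Gbound}) then gains a factor $h^{1/2}$.
\end{proof}

As for the semigroup in \cite{W}, the rate does not depend on the Lebesgue exponents. More precisely, in the setting of (\ref{main1}) and for $1\le r\le2\le s\le\infty$,
\[
\log\big\|e^{-2q^w/|\lambda|}(q^w-\lambda)^{-1}\big\|_{L^r\to L^s}=\A_q(\lambda)+\OO(\log|\lambda|).
\]
For the upper bound, place one factor $e^{-q^w/|\lambda|}$ on each side of the resolvent and use the polynomial short-time bounds of \cite[Theorem 1.1]{W}. For the lower bound, note that the operator equals $e^{-2\omega}(q^w-\lambda)^{-1}+\OO_{L^2\to L^2}(1)$, and that we tested the resolvent on translates of two fixed Gaussians.

\section{The Evolution Semigroup of an Analytic Operator}

Let $P$ satisfy (A1)--(A3). Then $P^*$ does too. For $\chi\in C_0^\infty(\R^{2n})$, the commutators $[P,\chi(\epsilon\,\cdot)^w]$ are bounded uniformly as $\epsilon\to0$, because all derivatives of $p+hp_1$ of positive order are $\OO(1+|X|)$. Hence the Schwartz space is a core for $P$ and for $P^*$.

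We recall the action of $P$ on the FBI transform side; see \cite{Sj90}, \cite[Section 1.4]{HS} and \cite[Section 3]{HSS}. Until the end of the proof of Proposition \ref{loc}, the FBI transform may be any metaplectic one, and we identify $\C^n$ with $\R^{2n}$ through $\Lambda_\Phi$. Let $g$ be a bounded real function with small first and second derivatives, and put $\zeta(z)=\frac2i\p_z(\Phi-g)(z)$. For the transform $u$ of a Schwartz function,
\begin{equation}\label{contour}
Pu(z)=\frac1{(2\pi h)^n}\iint e^{i(z-y)\cdot\theta/h}\,(\tilde p+h\tilde p_1)\Big(\frac{z+y}2,\theta\Big)u(y)\,dy\,d\theta .
\end{equation}
The contour is $\theta=\zeta(\frac{z+y}2)+ic_0\,\overline{(z-y)}/\langle z-y\rangle$, where $\langle z\rangle=(1+z\cdot\bar z)^{1/2}$ and $c_0>0$ is small and fixed. Relative to the weight $e^{-(\Phi-g)/h}$, the exponential in (\ref{contour}) is bounded by $\exp(-c|z-y|^2/(h\langle z-y\rangle))$.

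We need the quantization--multiplication formula of \cite{Sj90} for our symbol class, so we recall its proof. Expand $\tilde p$ to first order at $(z,\zeta(z))$. This gives
\[
Pu=\tilde p(z,\zeta(z))u+\tilde p'_\zeta(z,\zeta(z))\cdot(hD_z-\zeta(z))u+\text{remainder}.
\]
Pair this with $u$ in the scalar product $(\cdot,\cdot)_g$ of $H_{\Phi-g}$. Then the last two terms both contribute $\OO(h)(mu,u)_g$. For the middle term this follows by an integration by parts. For the remainder it follows from Schur's test, since $m\ge1$ is Lipschitz.

Write $H=H_{\Im p}$. By Taylor's formula,
\[
\Re\tilde p(z,\zeta(z))=\Re p-Hg+\OO\big(|\nabla\Re p|\,|\nabla g|+m|\nabla g|^2\big).
\]
Since $|\nabla\Re p|^2\le C\Re p$ and $m\le1+\Re p$, we conclude that, for small $h$,
\begin{equation}\label{QM}
\Re(Pu,u)_g\ge\Big(\big(\tfrac12\Re p-Hg-C_1|\nabla g|^2-C_1h\big)u,u\Big)_g .
\end{equation}
The case $g=0$, for $P$ and $P^*$, shows that $P$ generates a semigroup with $\norm{e^{-tP/h}}\le e^{C_1t}$.

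For $\lambda\ne0$ and $K>0$, set $\hbar=h/|\lambda|$ and
\[
\Pi_eu=C_0^2h^{-n}\int_{|w|^2\le K|\lambda|}(u,e_w)\,e_w\,L(dw).
\]
Define $\Pi_k$ in the same way from the family $k_z$. The next proof uses time-dependent weights, as do \cite{Sj10,W2}.

\begin{proposition}\label{loc}
Let $0<\tau\le1$ and $U=e^{-\tau P/h}$. If $K$ is sufficiently large, $K|\lambda|\le1$, and $\hbar$ is sufficiently small, then
\begin{equation}\label{loc1}
\norm{(1-\Pi)U}+\norm{U(1-\Pi)}\le Ce^{-2/\hbar},\qquad\Pi=\Pi_e,\ \Pi_k .
\end{equation}
If in addition $\Res=(P-\lambda)^{-1}$ exists, then
\begin{equation}\label{loc2}
\norm\Res\le C\hbar^{-n}\sup_{|z|^2,|w|^2\le K|\lambda|}|(\Res e_w,k_z)|+Ch^{-1}e^{\tau/\hbar}.
\end{equation}
\end{proposition}

\begin{proof}
Let $g_t$, $0\le t\le\tau$, be weights as above, with $\p_tg_t$ bounded, such that
\begin{equation}\label{sub}
g_0\le0,\qquad(\p_t+H)g_t+C_1|\nabla g_t|^2\le\tfrac12\Re p .
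\end{equation}
By (\ref{QM}), $\Re(Pu,u)_{g_t}\ge((\p_tg_t-C_1h)u,u)_{g_t}$ on the core, and hence on the domain. Differentiating $\norm{e^{-tP/h}u}^2_{g_t}$, we get $\norm{Uu}_{g_\tau}\le C\norm u$. We make two choices of weight, each with a small $\delta>0$.

First take $f$ as in (A3), with $\epsilon=\tau/8$. Since $H$ grows at most linearly, there is a logarithmic cutoff $0\le\chi\le1$ that vanishes near the compact set in (A3), equals $1$ near infinity, and satisfies $|H\chi|\le\epsilon$. Put
\[
g_t=\delta\big((t-\epsilon-f)\chi-2\epsilon t\big).
\]
Then $(\p_t+H)g_t\le\delta(C\Re p-\epsilon)$ and $|\nabla g_t|^2=\OO(\delta^2)$, so (\ref{sub}) holds. Moreover $g_\tau\ge\delta\tau/2$ outside a ball $D$.

Next take $b=\chi_1\Re p$, where $\chi_1\in C_0^\infty(\R^{2n};[0,1])$ equals $1$ on a very large ball, and put
\[
g_t=\delta e^{-t}\int_0^tb\circ\exp(-sH)\,ds .
\]
Then $(\p_t+H)g_t=\delta e^{-t}b-g_t$. Since $|\nabla b|^2\le Cb$, we also have $|\nabla g_t|^2\le C\delta g_t$, so (\ref{sub}) holds again. By (A2) and the analyticity of the trajectories, $g_\tau>0$ on $\overline D\setminus\{0\}$. The Hessian of $g_\tau$ at $0$ is a positive multiple of the average of $\Re q$ along the flow of $H_{\Im q}$, which is positive definite because $S=\{0\}$ \cite{HP09}.

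Together, the two choices show that $U$ is bounded, uniformly in $h$, into the space with weight $\Phi-c\min(|X|^2,1)$. The same holds for $U^*$. We apply this to the FBI transforms associated to $k_z$ and to $e_w$, and obtain (\ref{loc1}) for large $K$.

Put $J=h^{-1}\int_0^\tau e^{-t(P-\lambda)/h}dt$. Then $\norm J\le Ch^{-1}e^{\tau/\hbar}$ and
\begin{equation}\label{J}
(P-\lambda)J=1-e^{\tau\lambda/h}U .
\end{equation}
Hence $\Res=J+e^{\tau\lambda/h}U\Res=J+e^{\tau\lambda/h}\Res U$. By (\ref{loc1}),
\[
\norm{\Res-\Pi_k\Res\Pi_e}\le2\norm J+Ce^{-1/\hbar}\norm\Res .
\]
Finally, $\norm{\Pi_k\Res\Pi_e}$ is at most the $L^2$ norm of the kernel $C_0^2h^{-n}(\Res e_w,k_z)$ on $\{|z|^2,|w|^2\le K|\lambda|\}$. This proves (\ref{loc2}).
\end{proof}

We return to the FBI transform of Section 2. The semigroup of $P$ need not exist at complex times. Nevertheless, the vectors $e_w$ with small $w$ can be propagated, with exponentially small errors, over any bounded set of complex times. The construction is the analytic WKB method of \cite[Chapter 9]{Sj82}. We give the estimates because the time is not small.

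\begin{proposition}\label{wkb}
Let $T>0$. There are $c,d>0$ and, for $|w|<d$, a holomorphic function $t\mapsto v_w(t)$ on $|t|<T$ with values in the domain of $P$, such that
\[
v_w(0)=e_w+\OO(e^{-c/h}),\qquad(h\p_t+P)v_w(t)=\OO(e^{-c/h})\quad\text{in }H_\Phi .
\]
For $|z|<d$,
\[
v_w(t,z)=c_\Phi h^{-n/2}a(t,z,w^\flat;h)\,e^{(\phi(t,z,w^\flat)-\Phi(w))/h}+\OO\big(e^{(\Phi(z)-c)/h}\big),
\]
where $a=a_0+\OO(h)$ is holomorphic and $|a_0|\asymp1$. All estimates are uniform.
\end{proposition}

\begin{proof}
Take $g=0$ in (\ref{contour}), and let $P_{\rm loc}$ be obtained by restricting the contour to $|y-z|\le d_1$, with $d_1$ small. Consider $e^{-\phi/h}P_{\rm loc}(e^{\phi/h}u)(z)$, where $u$ is bounded and holomorphic in $|y|<2d_1$. When $z=\eta=0$, the real part of the phase is at most $-c|y|^2$ on the contour, by (\ref{gen}). So the contour is a good one. Writing $\phi(z)-\phi(y)=(z-y)\cdot\vartheta(z,y)$ and translating $\theta$, we reduce the phase to $i(z-y)\cdot\theta$.

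Analytic stationary phase \cite[Chapter 2]{Sj82} now gives, for $|z|,|\eta|\le d_2\ll d_1$ and all $N\ge1$,
\begin{equation}\label{stat}
e^{-\phi/h}P_{\rm loc}(e^{\phi/h}u)=\sum_{j<N}h^jL_ju+\OO\big((CNh)^N\sup|u|\big).
\end{equation}
Here
\[
L_ju(z)=\frac1{j!}(\p_\theta\cdot D_y)^j\Big[\tilde p\Big(\frac{z+y}2,\theta-i\vartheta(z,y)\Big)u(y)\Big]_{y=z,\ \theta=0},
\]
plus the analogous term with $\tilde p_1$ and $j-1$. The differential operators $L_j$ do not depend on $d_1$. By Cauchy's inequalities,
\begin{equation}\label{cauchy}
|L_ju(z)|\le(Cj/\delta)^j\sup_{|y-z|\le\delta}|u(y)|,\qquad j\ge1,\quad 0<\delta\ll1 .
\end{equation}

We have $L_0=-\p_t\phi$ by (\ref{eik}). It remains to solve
\[
(\p_t+L_1)a_k=-\sum_{j=1}^kL_{j+1}a_{k-j},\qquad a_0|_{t=0}=1,\qquad a_k|_{t=0}=0\quad(k\ge1).
\]
The principal part of $\p_t+L_1$ is differentiation along the characteristics of (\ref{eik}), so $a_0$ is holomorphic and nowhere zero. Use $z'=\phi'_\eta$ in place of $z$ as a coordinate, and conjugate by $a_0$. Then $\p_t+L_1$ becomes $\p_t$, while (\ref{cauchy}) persists on a ball $|z'|<2d_0$, uniformly for $|t|\le T$.

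By iteration, $a_k/a_0$ is a sum of fewer than $2^k$ terms, indexed by the decompositions $k=j_1+\dots+j_l$ with $j_i\ge1$. Each term is an $l$-fold time-ordered integral of $\pm L_{j_1+1}\cdots L_{j_l+1}1$. Use (\ref{cauchy}) with $\delta=d_0j_i/k$ for the $i$th factor. On $|z'|<d_0$ the term is then bounded by
\[
(Ck)^{k+l}\,T^l/l!\le(Ck)^ke^{CTk}.
\]
Hence $|a_k|\le C^{k+1}k^k$ for $|t|\le T$ and $(z,\eta)$ in a fixed neighborhood of $0$. We choose $d_1$ so that this neighborhood includes $|z|\le3d_1$.

Let $a=\sum_{k\le N_0}h^ka_k$, where $N_0=\lfloor1/(C_2h)\rfloor$ and $C_2$ is large. Apply (\ref{stat}) to $a_k$ with $N=N_0+2-k$. All terms except the remainders cancel, and we get
\begin{equation}\label{locsol}
e^{-\phi/h}(h\p_t+P_{\rm loc})(e^{\phi/h}a)=\OO(e^{-c/h}),\qquad|z|,|\eta|\le d_2 .
\end{equation}

Let $\chi\in C_0^\infty(\{|z|<3d_1\})$ equal $1$ for $|z|\le2d_1$. Put
\[
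\tilde v=c_\Phi h^{-n/2}\chi\,a\,e^{(\phi-\Phi(w))/h},\qquad\eta=w^\flat,
\]
and let $v_w$ be the orthogonal projection of $\tilde v$ onto $H_\Phi$. By (\ref{gen}), $\Re\phi-\Phi(z)\le-\frac12\Phi(z)+C|w|^2$ on the support of $\chi$. So for $|w|<d\ll d_2$, the function $e^{-\Phi/h}\tilde v$ is exponentially small in $|z|\ge d_2/2$, and $e^{-\Phi/h}\bar\p\tilde v$ is exponentially small everywhere.

H\"ormander's $L^2$ estimate for $\bar\p$ and the Gaussian decay of the Bergman kernel show that $\langle z\rangle^Ne^{-\Phi/h}(v_w-\tilde v)=\OO_N(e^{-c/h})$ in $L^2$ for every $N$, and likewise for the $t$-derivative. The mean value inequality gives the pointwise statement. By the kernel bound for (\ref{contour}), $(h\p_t+P)v_w$ is exponentially small in $|z|\ge d_2$. In $|z|\le d_2$ it agrees with $(h\p_t+P_{\rm loc})\tilde v$ up to an exponentially small error, and (\ref{locsol}) applies. Since $\tilde v(0)=\chi e_w$, the proof is complete.
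\end{proof}

\section{The Conclusion of the Proof of Theorem \ref{T2}}

Write $\omega=\lambda/|\lambda|\in\K$ and $\hbar=h/|\lambda|$. Fix $0<\tau\le1$ with $2\tau\le\min_\K\A_q$. Fix $K$ as in Proposition \ref{loc}, so large that $|z|^2,|w|^2<K$ on $\M$.

We replace $\gamma_\omega$ by a finite contour $\gamma'_\omega$. It follows $\gamma_\omega$ up to $s=s_0$, and then runs with $s=s_0$ and decreasing $r$ to the point $t_\omega$ where $\Re(\omega t_\omega)=-2$. We take $s_0$ so large that $|e^{-tB}|\le\frac12$ on this last segment and on the discarded part of $\gamma_\omega$. By (\ref{square}), the inequality (\ref{oncontour}) and Proposition \ref{geom} remain valid for $\gamma'_\omega$.

Let $L$ be so large that $|X|<L$ and $|t|<L$ for the trajectories in $\M$. Choose $T>L$ such that the disc $|t|<T$ contains all the contours $\gamma'_\omega$. In what follows, $|\lambda|$ and $\hbar$ are small depending on these choices.

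\medskip\noindent\emph{Step 1: invertibility.} For $|w|^2\le K|\lambda|$, put
\[
u_w=\frac1h\int_{\gamma'_\omega}e^{\lambda t/h}v_w(t)\,dt .
\]
Since $|e^{-t_\omega B}|\le\frac12$, we have $\Re\phi(t_\omega,z,w^\flat)-\Phi(z)-\Phi(w)\le-c|z|^2$ near $0$. The construction of $v_w$ then gives $\norm{v_w(t_\omega)}\le C$. By Proposition \ref{wkb},
\begin{equation}\label{quasi}
(P-\lambda)u_w=v_w(0)-e^{\lambda t_\omega/h}v_w(t_\omega)+\OO\big(h^{-1}e^{(T|\lambda|-c)/h}\big)=e_w+\OO(e^{-2/\hbar}).
\end{equation}
Define $\Res_0u=C_0^2h^{-n}\int_{|w|^2\le K|\lambda|}(u,e_w)\,u_w\,L(dw)$. Then $(P-\lambda)\Res_0=\Pi_e+\OO(\hbar^{-n}e^{-2/\hbar})$. By (\ref{loc1}) and (\ref{J}),
\[
(P-\lambda)\big(J+e^{\tau\lambda/h}\Res_0U\big)=1+\OO(\hbar^{-n}e^{-1/\hbar}).
\]
So $P-\lambda$ is surjective. The same argument applies to $P^*-\bar\lambda$, and hence $\Res=(P-\lambda)^{-1}$ exists.

\medskip\noindent\emph{Step 2: the matrix elements.} We rescale $z$ and $w$ by $\sigma=|\lambda|^{1/2}$. By (\ref{gen}),
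\[
\widehat\Psi(t,z,w):=\sigma^{-2}\Psi_\lambda(t,\sigma z,\sigma w)=\psi_\omega(t,z,w)+\OO(\sigma)
\]
on bounded sets, with all derivatives. Put $I(z,w)=\int_{\gamma'_\omega}e^{\widehat\Psi/\hbar}a\,dt$, with the amplitude rescaled in the same way. From (\ref{coh}), (\ref{quasi}) and Proposition \ref{wkb},
\begin{equation}\label{matrix}
|(\Res e_{\sigma w},k_{\sigma z})|=c_\Phi c'_\Phi h^{-1}|I(z,w)|+\OO\big(1+e^{-2/\hbar}\norm\Res\big),\qquad|z|^2,|w|^2\le K .
\end{equation}

Let $\M'$ be the projection of $\M$ to the variables $(\omega,z,w)$. By (\ref{saddle}) this projection is injective, so $t_*$ is a continuous function on the compact set $\M'$. Let $\mathcal V$ be a small neighborhood of $\M'$ in $\K\times\C^{2n}$. For $(\omega,z,w)\in\overline{\mathcal V}$ and small $\sigma$, the function $t\mapsto\widehat\Psi$ has a unique critical point $t_c$ near $t_*$, and it is non-degenerate. Put
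\[
\ell_\lambda(z,w)=\Re\widehat\Psi(t_c,z,w).
\]
By (\ref{saddle}), a small displacement of the contour passes through $t_c$ and has there the only maximum of $\Re\widehat\Psi$, which is non-degenerate. The method of steepest descent gives
\begin{equation}\label{near}
|I(z,w)|\asymp\hbar^{1/2}e^{\ell_\lambda(z,w)/\hbar}\qquad\text{uniformly on }\overline{\mathcal V}.
\end{equation}

Now let $(\omega,z,w)\notin\M'$. By Point 4 of Proposition \ref{geom}, $\p_t\psi_\omega\ne0$ wherever $\Re\psi_\omega=\A_q(\omega)$ on $\gamma'_\omega$. At the two endpoints, $\Re\psi_\omega\le0$. A small deformation of the contour along $-\nabla_t\Re\psi_\omega$, with fixed endpoints, therefore makes the maximum strictly less than $\A_q(\omega)$. This property is stable under small perturbations. Fix a neighborhood $\mathcal V'\Subset\mathcal V$ of $\M'$. By compactness there is $\delta>0$ such that, for small $\sigma$,
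\begin{equation}\label{far}
|I(z,w)|\le Ce^{(\A_q(\omega)-\delta)/\hbar},\qquad(\omega,z,w)\notin\mathcal V',\quad|z|^2,|w|^2\le K .
\end{equation}

\medskip\noindent\emph{Step 3: identification of the exponent.} Let $\ell^*_\lambda$ be the maximum of $\ell_\lambda(z,w)$ over $\{(z,w):(\omega,z,w)\in\overline{\mathcal V}\}$. For the unperturbed phase $\psi_\omega$, this maximum is $\A_q(\omega)$. Indeed, this value is attained on $\M'$, and it cannot be exceeded, by (\ref{oncontour}) and (\ref{near}). Hence
\begin{equation}\label{lstar}
\ell^*_\lambda=\A_q(\omega)+\OO(\sigma).
\end{equation}
Comparing (\ref{near}) with (\ref{far}) as $h\to0$, we see that $\ell_\lambda\le\A_q(\omega)-\delta$ on $\overline{\mathcal V}\setminus\mathcal V'$. So $\ell^*_\lambda$ is attained at an interior point, and there $(t_c,z,w)$ is a critical point of $\Re\widehat\Psi$ in all variables. By Proposition \ref{crit}, it yields a returning trajectory of energy $\lambda$ and action $|\lambda|\ell^*_\lambda$. This trajectory satisfies (\ref{adm}), since it is close to $\M$ after rescaling.

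Conversely, consider a sequence of returning trajectories satisfying (\ref{adm}), with $\lambda\to0$ and action at least $|\lambda|\ell^*_\lambda$. After rescaling, any limit point is a returning trajectory of $q$ with $\Im t\ge0$ and action at least $\A_q(\omega)$. By Proposition \ref{geom} it belongs to $\M$. Thus, for small $\lambda$, any such trajectory has $(\omega,z,w)\in\mathcal V$ and $t=t_c$, and its action is $|\lambda|\ell_\lambda(z,w)\le|\lambda|\ell^*_\lambda$. We have shown that
\[
\A_p(\lambda)=|\lambda|\,\ell^*_\lambda .
\]
In particular, $\A_p(\lambda)$ does not depend on $L$, and (\ref{lstar}) gives $\A_p(\lambda)=\A_q(\lambda)+\OO(|\lambda|^{3/2})$.

Finally, (\ref{near}) and (\ref{far}) give $\sup|I|\asymp\hbar^{1/2}e^{\A_p(\lambda)/h}$. The left-hand side of (\ref{matrix}) is at most $\norm\Res$, which proves the lower bound in (\ref{main2}). For the upper bound, insert (\ref{matrix}) into (\ref{loc2}), absorb the term $\OO(\hbar^{-n}e^{-2/\hbar})\norm\Res$, and use $\tau<\ell^*_\lambda$. This completes the proof of Theorem \ref{T2}. \qed

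\section{The Proof of Theorem \ref{T3}}

The $\mu_j$ are now distinct, so we may choose coordinates in which $B$ is diagonal. Since $\mathcal C^\circ\neq\emptyset$, we have $n\ge2$ and the $\mu_j$ span $\C$ over $\R$. For $x\in\C^n$, put
\[
\varphi_x(t)=\omega t+\sum_jx_je^{-\mu_jt},\qquad\varphi^\#_x(t)=\Re(\omega t)+\sum_j|x_je^{-\mu_jt}| .
\]
Suppose that all $x_j\ne0$. Then $\varphi_x^\#$ is strictly convex, and it is proper because $\omega\in\mathcal C^\circ$. Let $t_x$ be its minimum point, which is real analytic in $x$. Define
\[
M(x)=\varphi^\#_x(t_x),\qquad\ell(x)=\inf_\gamma\max_\gamma\Re\varphi_x,
\]
where $\gamma$ runs over the paths from $0$ to $t_x$. Let
\[
N(x)=\min\{\Phi(z)+\Phi(w):z_jw^\flat_j=x_j\text{ for all }j\},
\]
which is a continuous function of $x$. The rate in Theorem \ref{T3} is
\begin{equation}\label{Ainner}
\A_q(\omega)=\esssup_{x\in\C^n}\big(\max(M(x),\ell(x))-N(x)\big).
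\end{equation}
The term $\ell$ is the contribution of saddle points, as before, and $M$ is that of the nearby eigenvalues.

Put $h=1/|\lambda|$, $\Res=(Q-h\lambda)^{-1}$ and $E=h(\lambda-\rho)$, so that $E\to\omega$. Comparing Taylor coefficients in $(Q-h\lambda)\Res e_w=e_w$, we find
\begin{equation}\label{W}
|(\Res e_w,k_z)|=c_\Phi c'_\Phi|W_h(x)|e^{-(\Phi(z)+\Phi(w))/h},\qquad W_h(x)=\sum_{\alpha\in\N^n}\frac{(x/h)^\alpha}{\alpha!\,(h\alpha\cdot\mu-E)},
\end{equation}
where $x_j=z_jw_j^\flat$. Termwise computation gives $(hBx\cdot\p_x-E)W_h=e^{\sum x_j/h}$ and
\begin{equation}\label{shift}
W_h(x)=\frac1h\int_0^te^{(\varphi_x(s)+(E-\omega)s)/h}\,ds+e^{Et/h}W_h(e^{-tB}x),\qquad t\in\C .
\end{equation}
By the hypothesis on the distance to the spectrum, $h\log|W_h(x)|\le\sum|x_j|+o(1)$.

We shall use the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}. A sequence $u_k$ of plurisubharmonic functions that is locally bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$ to a plurisubharmonic function $u$. Along this subsequence, $\limsup\sup_D(u_k-f)\le\sup_D(u-f)$ for compact $D$ and continuous $f$. We refer to this inequality as Hartogs' lemma.

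\begin{proposition}\label{psh}
We have $h\log|W_h|\to\max(M,\ell)$ in $L^1_{\rm loc}(\C^n)$.
\end{proposition}

\begin{proof}
The differential equation for $W_h$ and Cauchy's inequalities exclude convergence to $-\infty$. Let $u$ be the limit of a subsequence. The same reasoning, with Hartogs' lemma, gives the first inequality in
\begin{equation}\label{ubounds}
\Re\varphi_x(0)\le u(x)\le\sum|x_j| .
\end{equation}
Put $u_x(t)=\Re(\omega t)+u(e^{-tB}x)$. By (\ref{shift}) and Hartogs' lemma, for every $x$ and every path $\gamma$ from $0$ to $t$,
\begin{equation}\label{transport}
u(x)\le\max\big(u_x(t),\max_\gamma\Re\varphi_x\big),\qquad u_x(t)\le\max\big(u(x),\max_\gamma\Re\varphi_x\big).
\end{equation}
In particular, $u\le\max(M,\ell)$. We prove that equality holds almost everywhere.

Fix $a\in(0,\infty)^n$ with $a\cdot\mu=\omega$, and write $|a|_1=\sum a_j$. Consider the torus $\mathbb T_a=\{x:|x_j|=a_j\text{ for all }j\}$ and its closed subset $Y=\{x\in\mathbb T_a:u(x)=|a|_1\}$.

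\medskip\noindent\emph{Step 1: $Y$ contains a point other than $a$.} Choose $a^h\to a$ in $(0,\infty)^n$ with $a^h\cdot\mu=E$. The Fourier coefficients of $\theta\mapsto W_h(a^he^{i\theta})$ are
\[
c_\alpha=\frac{(a^h/h)^\alpha}{\alpha!\,h\,y_\alpha},\qquad y_\alpha=\alpha\cdot\mu-E/h .
\]
The factor $(a^h/h)^\alpha/\alpha!$ is largest at $\alpha=\lfloor a^h/h\rfloor$, and there $y_\alpha=\OO(1)$. So if $\beta$ maximizes $|c_\beta|$, then $y_\beta=\OO(1)$ and $|c_\beta|\ge e^{(|a|_1-o(1))/h}$. Since $|y_\beta|\ge e^{-o(1/h)}$, Stirling's formula also gives $h\beta\to a$. With $\beta'=\beta-(1,0,\dots,0)$, it follows that
\begin{equation}\label{ratio}
\frac{c_{\beta'}}{c_\beta}=(1+o(1))\,\frac{y_\beta}{y_\beta-\mu_1}
\end{equation}
stays at a positive distance from $1$.

Suppose that $Y\subset\{a\}$. Let $\chi\in C_0^\infty(\R)$ equal $1$ near $0$, and let $\epsilon>0$ be small. By Hartogs' lemma there is $\delta>0$ such that, for $\theta\in[-\pi,\pi]^n$,
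\[
(e^{i\theta_1}-1)W_h(a^he^{i\theta})=(e^{i\theta_1}-1)\chi(\theta_1/\epsilon)W_h(a^he^{i\theta})+\OO\big(e^{(|a|_1-\delta)/h}\big).
\]
The Fourier coefficients of $(e^{i\theta_1}-1)\chi(\theta_1/\epsilon)$ have $\ell^1$ norm $\OO(\epsilon)$. Taking the coefficient of index $\beta$, we get $|c_{\beta'}-c_\beta|\le(C\epsilon+o(1))|c_\beta|$. For small $\epsilon$ this contradicts (\ref{ratio}).

\medskip\noindent\emph{Step 2: $Y=\mathbb T_a$.} Let $x\in Y\setminus\{a\}$, so that $\Re\varphi_x(0)<|a|_1$. Let $V\subset\R^n$ be the plane spanned by $\Re\mu$ and $\Im\mu$. Given a small $\zeta\in V+iV$, choose a small $t$ with $\Re(t\mu)=\Re\zeta$. Then $e^{-tB}e^\zeta x\in\mathbb T_a$ and $\Re(\omega t)=a\cdot\Re\zeta$. The first inequality in (\ref{transport}), on the segment $[0,t]$, gives
\[
u(e^\zeta x)-a\cdot\Re\zeta\le|a|_1 .
\]
The left-hand side is plurisubharmonic in $\zeta$, and equality holds at $\zeta=0$. By the maximum principle, equality holds near $0$. Thus $e^{iv}x\in Y$ for all small $v\in V$.

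The set $\{v\in V:e^{iv}x\in Y\}$ is therefore closed, and it is open away from the discrete set where $e^{iv}x=a$. A discrete set does not disconnect a plane, so $e^{iV}x\subset Y$. By the independence hypothesis, no non-zero integer vector is orthogonal to $V$. By Kronecker's theorem, $e^{iV}x$ is dense in $\mathbb T_a$, and hence $Y=\mathbb T_a$.

\medskip\noindent\emph{Step 3: the case $\ell(x)<M(x)$.} The equation for the minimum of $\varphi_x^\#$ says that the numbers $a_j=|x_je^{-\mu_jt_x}|$ satisfy $a\cdot\mu=\omega$. So $u_x(t_x)=M(x)$ by Step 2. If $\ell(x)<M(x)$, the second inequality in (\ref{transport}) gives $u(x)\ge M(x)$, as required.

\medskip\noindent\emph{Step 4: the case $\ell(x)\ge M(x)$.} Almost every $x$ has the following properties.
\begin{enumerate}
\item[(i)] The critical points of $\varphi_x$ are non-degenerate. Their critical values have distinct real parts and distinct imaginary parts.
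\item[(ii)] No critical value has real part $M(x)$.
\item[(iii)] $\Re\varphi_x(t_x)<M(x)$.
\end{enumerate}
Indeed, non-degeneracy follows from Sard's theorem on the manifold $\{(t,x):\varphi_x'(t)=0\}$. The non-degenerate critical points lie on countably many holomorphic branches $t(x)$. Along a branch, the critical value has gradient $(e^{-\mu_jt(x)})_j$, and this gradient determines $t(x)$. This proves (i). If $\Re\varphi_x(t(x))=M(x)$ on a set of positive measure, then this holds identically on the branch. Differentiation shows that the holomorphic functions $x_je^{-\mu_jt(x)}$ are then positive, hence constant. This confines $x$ to a curve, which is impossible since $n\ge2$, and (ii) follows. Finally, (iii) fails only if $x=e^{tB}a$ for some $t\in\C$ and some $a\in(0,\infty)^n$ with $a\cdot\mu=\omega$. Such $x$ form a set of real dimension at most $n$.

Fix such an $x$ with $\ell(x)\ge M(x)$. If $\ell(x)=\Re\varphi_x(0)$, then $u(x)\ge\ell(x)$ by (\ref{ubounds}). Otherwise, by (iii), there is a regular value $\ell_0<\ell(x)$ of $\Re\varphi_x$ that exceeds its values at $0$ and at $t_x$.

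We claim that $\varphi_x$ oscillates by at least some $c>0$ on every connected set of diameter at least $1$. The functions $s\mapsto\varphi_x(t+s)-\varphi_x(t)$ lie in the span of $s$ and the $e^{-\mu_js}-1$. Their norms are bounded below, because the coefficient of $s$ is $\omega$. If the claim failed, normalization and passage to a limit would give a non-zero entire function with a zero on every circle of radius less than $\frac12$ about $0$. This is impossible, and the claim follows.

Along a line of steepest descent, $\Im\varphi_x$ is constant and $\Re\varphi_x$ decreases. By the claim, the lines starting from a compact set stay in a bounded set as long as $\Re\varphi_x\ge\ell_0$. Take an analytic path from $0$ to $t_x$ on which $\Im\varphi_x$ is not constant, and push it down along these lines to the level $\ell_0$. Only finitely many of its points run into a saddle point. The path is thus homologous to a chain made of arcs in $\{\Re\varphi_x\le\ell_0\}$ and finitely many arcs of steepest descent through saddle points, the latter with non-zero integer multiplicities.

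The support of this chain connects $0$ to $t_x$, so its highest saddle point lies at a level $\ell'\ge\ell(x)$. This saddle point is unique by (i), and $\ell'>M(x)$ by (ii). Take $t=t_x$ in (\ref{shift}). By the method of steepest descent, the integral has modulus $e^{(\ell'+o(1))/h}$, while the last term is at most $e^{(M(x)+o(1))/h}$. Hence $u(x)\ge\ell'\ge\ell(x)$.

We have shown that every subsequential limit equals $\max(M,\ell)$ almost everywhere, which proves the proposition.
\end{proof}

We now finish the proof of Theorem \ref{T3}. Let $u$ be the plurisubharmonic limit in Proposition \ref{psh}. By the sub-mean value property, $\sup(u-N)=\esssup(u-N)=\A_q(\omega)$. This number is non-negative, because $u(0)=N(0)=0$. By (\ref{W}), $\norm\Res\ge c|W_h(x)|e^{-N(x)/h}$ for all $x$, and therefore
\[
\liminf h\log\norm\Res\ge\A_q(\omega).
\]
For the upper bound we use (\ref{loc2}) with $P=Q$. In this case the estimate is invariant under dilations, so the restriction on the size of the spectral parameter may be dropped. With (\ref{W}) and Hartogs' lemma it gives, for each $0<\tau\le1$, a compact set $D_\tau$ such that
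\[
\limsup h\log\norm\Res\le\max\big(\tau,\sup_{D_\tau}(u-N)\big)\le\max(\tau,\A_q(\omega)).
\]
The middle term is finite, so the lower bound shows that $\A_q(\omega)<\infty$. We let $\tau\to0$ and recall that $\norm{(q^w-\lambda)^{-1}}=h\norm\Res$. This completes the proof of Theorem \ref{T3}. \qed

\end{document}
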